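\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\BV}{\mathbf{BV}}
\newcommand{\Lu}{\mathbf{L^1}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{On the H\"older Well Posedness of\\ Conservation Laws with Large BV Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider strictly hyperbolic systems of conservation laws with data of large total variation. The stability condition on the large jumps that is known to give local existence is shown to give also uniqueness and H\"older continuous dependence in $\Lu$. In general, the range of exponents obtained cannot be enlarged. The flux need not be genuinely nonlinear: the large waves may be composite, with sonic shocks attached to large rarefactions.

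\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35L65, 35L67, 35B30.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for a strictly hyperbolic system of $n$ conservation laws
\begin{equation}\label{CP}
\left\{\begin{array}{l@{\qquad}l}
\partial_t u+\partial_x f(u)=0 & t>0,\ x\in\R\\
u(0,x)=u_o(x) & x\in\R
\end{array}\right.
\end{equation}
when the total variation of $u_o$ is finite but large. For small variation, (\ref{CP}) is well posed in $\Lu$, see~\cite{Book,BLY} for genuinely nonlinear or linearly degenerate fields and~\cite{BB} for general ones. Since waves have finite speed, the local problem with large data reduces to the study of small perturbations of the self similar solution $U(x/t)$ issuing from one large jump.

Two stability conditions on $U$ are found in the literature, see~\cite{L05} for a comparison. The \emph{$\BV$ condition} asks that repeated reflections among the large waves damp the strength of small waves. It yields existence, see Schochet~\cite{Schochet} and Lewicka~\cite{L04}. The more restrictive \emph{$\Lu$ condition} asks the same of the $\Lu$ norm of perturbations. It yields Lipschitz continuous dependence, see~\cite{BC} for $n=2$, \cite{L00,LT} for patterns of shocks and~\cite{L04} in general. Under the $\BV$ condition alone, uniqueness is proved in~\cite{BC} for $n=2$ and in~\cite{L00} for patterns of shocks, but we know of no general estimate on the dependence on the data.

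Moreover, in these works each large wave is a compressive shock, a contact discontinuity or a rarefaction. When the flux is not convex, as in elasticity, $U$ typically contains \emph{sonic} shocks, which move at a characteristic speed and are attached to large rarefactions. Existence results near sonic phase boundaries are in~\cite{CC,CST}. To our knowledge, well posedness for large data has remained open for such fluxes.

Below, we address both questions. To $U$ we associate an exponent $\beta_*\geq0$, the $\BV$ condition being equivalent to $\beta_*<1$. For $\beta\in\left]\beta_*,1\right[$, we construct the solutions near $U$ and prove that any two of them satisfy
\begin{equation}\label{Holder}
\norm{u(t)-v(t)}_{\Lu}\leq L\left(d+t^\beta d^{1-\beta}\right),\qquad d=\norm{u(0)-v(0)}_{\Lu},
\end{equation}
see Theorem~\ref{thm:RP}. This estimate may fail for all $\beta<\beta_*$, see Proposition~\ref{prop:sharp}. Sonic shocks are allowed. We do assume that each field is genuinely nonlinear or linearly degenerate near the states \emph{attained} by $U$, but nothing of the kind is needed at the states that its shocks jump over. Local well posedness for large data follows, see Theorem~\ref{thm:main}, with applications to nonconvex elasticity and to gas dynamics.

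In the proof, each large jump is treated as a moving boundary. As in~\cite{CG} for boundaries and in~\cite{LT,L04} for large waves, the functional of~\cite{BLY} is weighted so that the characteristics reaching a boundary pay for those leaving it. Here, the weights depend on $x/t$ and the functional is allowed to grow as $t^\beta$. This growth makes the $\Lu$ condition unnecessary. It also absorbs the errors made in aligning the large jumps of two solutions, and it permits weights that concentrate at sonic shocks.

Section~\ref{sec:RP} presents the results on perturbations of $U$ and Section~\ref{sec:Large} those on general data. All proofs are collected in Sections~\ref{sec:P1} and~\ref{sec:P2}.

\section{The Perturbed Riemann Problem}
\label{sec:RP}

Our standing assumption on the flux is the following.
\begin{description}
\item[($\boldsymbol f$)] $f$ is smooth on an open set $\Omega\subseteq\R^n$, where $Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$.
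\end{description}
The right and left eigenvectors satisfy $l_i\cdot r_j=\delta_{ij}$, and we set $\lambda_0=-\infty$, $\lambda_{n+1}=+\infty$. A state is \emph{regular} if, in a neighborhood of it, each field is either genuinely nonlinear or linearly degenerate. In the former case we normalize $\nabla\lambda_j\cdot r_j=1$. On the reference solution $U=U(\xi)$, $\xi=x/t$, we assume:
\begin{description}
\item[($\boldsymbol U$)] $U(x/t)$ is a weak solution made of finitely many constant states, centered rarefactions and jumps, and all states $U(\xi\pm)$ are regular. For each jump, with speed $s$ and sides $U^\pm$, there is a $k$ such that
\begin{gather}
\lambda_{k-1}(U^-)<s\leq\lambda_k(U^-),\qquad \lambda_k(U^+)\leq s<\lambda_{k+1}(U^+),\label{Lax0}\\
\det\left[r_1(U^-)\cdots r_{k-1}(U^-)\quad U^+-U^-\quad r_{k+1}(U^+)\cdots r_n(U^+)\right]\neq0.\label{Majda}
\end{gather}
A side where $\lambda_k=s$ is called \emph{sonic}. If the $k$-th field is linearly degenerate at a sonic side, then the jump is a usual contact discontinuity: $U^-$ and $U^+$ are joined by an integral curve of $r_k$ near which this field is linearly degenerate.
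\end{description}
Condition~(\ref{Majda}) is that of Majda~\cite{Majda}.

Choose points $s_1<\dots<s_M$ that include all the jumps. The remaining ones, called \emph{cuts}, lie inside constant states and differ from the characteristic speeds of these states. Let $I_0,\dots,I_M$ be the closed intervals that these points determine. Let $U_p$ be the restriction of $U$ to the interior of $I_p$, extended continuously by constants to $\R$. The family $k$ is \emph{resonant} in $I_p$ if $\lambda_k(U_p(\xi))=\xi$ for some $\xi\in I_p$. Any other family $j$ is \emph{transversal}, and $\varsigma_j=\sgn(\lambda_j-\xi)$ is constant on $I_p$. We require that:
\begin{itemize}
\item at most one family is resonant in each $I_p$, and none in $I_0$ and $I_M$;
\item if $k$ is resonant in $I_p$, then the set where $\lambda_k=\xi$ is an interval $[\theta^-,\theta^+]$, possibly a point, and it contains those endpoints of $I_p$ that are jumps.
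\end{itemize}
For instance, put one cut in each maximal open interval free of jumps and resonances. We call $I_p$ a \emph{fan interval} if a genuinely nonlinear family $k$ is resonant in it. There, $\chi$ is the characteristic function of $[\theta^-,\theta^+]$, so that $U_p'=\chi\,r_k$, and $\Gamma_{ij}=(Dl_i\,r_k)\cdot r_j$. On the other intervals $U_p$ is constant and we set $\chi=0$.

At each $s_p$ there are $2n$ characteristics, $n$ on each side. Those moving strictly away from $x=s_pt$ are \emph{outgoing} and are labeled by $a$. The others, sonic ones included, are \emph{incoming} and are labeled by $b$. The reflection coefficients $R_{ab}$ are defined by
\[
r_b-\sum_aR_{ab}\,r_a\in\R\,(U^+-U^-).
\]
At a cut, $R$ simply pairs the two characteristics of the same family. Note that a resonant family always enters its interval at a cut.

A \emph{system of weights} consists of a positive Lipschitz function $w_j$ on $I_p$ for every $p$ and every transversal $j$, constant if $I_p$ is unbounded. Let $\beta_*$ be the infimum of those $\beta>0$ for which some system of weights satisfies
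\begin{gather}
(\lambda_j-\xi)\,w_j'+\chi\,|\lambda_j-\xi|\Big(\varsigma_j\Gamma_{jj}w_j+\sum_{i\neq j,k}|\Gamma_{ij}|\,w_i\Big)\leq\beta\,w_j\quad\mbox{a.e.\ in each }I_p,\label{S1}\\
\sum_a|R_{ab}|\,w_a<w_b\quad\mbox{at each }s_p.\label{S2}
\end{gather}
Here the coefficients are computed at $U_p(\xi)$ and only transversal $j,a,b$ appear. Our stability assumption is:
\begin{description}
\item[($\boldsymbol S$)] $\beta_*<1$.
\end{description}

\begin{lemma}\label{lem:S}
Set $B_{ij}=l_i\cdot(Dr_k\,r_j-Dr_j\,r_k)$ and $\tilde R_{ab}=R_{ab}(\lambda_b-s_p)/(\lambda_a-s_p)$. Then ($\boldsymbol S$) holds if and only if some system of weights $\omega_j$ satisfies
\begin{equation}\label{BVc}
\varsigma_j\omega_j'+\chi\,\mathcal B_j\leq0,\qquad\sum_a|\tilde R_{ab}|\,\omega_a<\omega_b,
\end{equation}
where $\mathcal B_j=\varsigma_jB_{jj}\omega_j+\sum_{i\neq j,k}|B_{ij}|\,\omega_i$ and equality is allowed at the cuts.
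\end{lemma}

\noindent By~(\ref{BVc}), the weighted strength of infinitesimal waves does not increase across the rarefactions of $U$ and decreases at its jumps. Thus ($\boldsymbol S$) is the $\BV$ condition, in the weighted form of~\cite{L04}, written so as to cover sonic shocks.

We now introduce the domains. For a fan interval, choose $k$-Riemann invariants $\pi$ so that $(\pi,\lambda_k)$ are coordinates near the range of $U_p$, and let $\mathcal V_p(u)$ be $\tv(\pi(u))$ plus the negative variation of $\lambda_k(u)$. For the other intervals, $\mathcal V_p(u)=\tv(u)$. For $t>0$ and small $\delta$, a function $u$ is in $\D_t^\delta$ if there are points $-\infty=\gamma_0<\gamma_1<\dots<\gamma_{M+1}=+\infty$ such that $\gamma_p=s_pt$ at cuts, $|\gamma_p-s_pt|\leq\delta t$ at jumps, and
\[
|u(x)-U_p(x/t)|\leq\delta,\qquad\mathcal V_p(u)\leq\delta\qquad\mbox{on each }\left]\gamma_p,\gamma_{p+1}\right[.
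\]
These sets are closed in $\mathbf{L^1_{loc}}$ and bounded in $\BV$, uniformly in $t$.

\begin{definition}\label{def:sol}
A solution on $[0,T]$ is a weak solution $u$, continuous from $[0,T]$ to $\mathbf{L^1_{loc}}$, with relatively compact range in $\Omega$ and with $\tv(u(t))$ bounded, such that for a.e.~$t$ every jump $(u^-,u^+)$ of $u(t)$ has a Rankine--Hugoniot speed $s$ satisfying, for some $k$,
\begin{equation}\label{Lax}
\lambda_k(u^+)\leq s\leq\lambda_k(u^-).
\end{equation}
\end{definition}

Denote by $U_o$ the Riemann datum of $U$ and set $\norm{w}_{\BV}=\sup|w|+\tv(w)$. Fix $\hat\lambda$ exceeding by at least $1$ all the $|s_p|$, and all the $|\lambda_j|$ on the compact set of states considered. For an open interval $J=\left]y,y'\right[$, we write $J_t=\,]y+\hat\lambda t,\,y'-\hat\lambda t[$.

\begin{theorem}\label{thm:RP}
Assume ($\boldsymbol f$), ($\boldsymbol U$), ($\boldsymbol S$) and fix $\beta\in\left]\beta_*,1\right[$. There exist positive $\delta_o$ and $L$ such that:
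\begin{enumerate}[1)]
\item if $\norm{u_o-U_o}_{\BV}\leq\delta\leq\delta_o$, then (\ref{CP}) has a global solution with $u(t)\in\D_t^{L\sqrt\delta}$ for all $t>0$;
\item any two solutions with $u(t),v(t)\in\D_t^{\delta_o}$ for $t\in\left]0,T\right]$ satisfy
\[
\norm{u(t)-v(t)}_{\Lu}\leq L\,(t/\tau)^\beta\,\norm{u(\tau)-v(\tau)}_{\Lu}\qquad\mbox{for }0<\tau\leq t\leq T;
\]
\item they also satisfy~(\ref{Holder}), so that they coincide if $u(0)=v(0)$;
\item let $J_T\supset[-\hat\lambda T,\hat\lambda T]$. Then 2) and 3) hold, with the norms at time $t$ taken on $J_t$, for solutions defined only for $x\in J_t$ whose extensions by constants lie in $\D_t^{\delta_o}$.
\end{enumerate}
\end{theorem}

\noindent The threshold $\beta_*$ cannot be lowered in general.

\begin{proposition}\label{prop:sharp}
Every number in $\left]0,1\right[$ is the exponent $\beta_*$ of some $f$ and $U$ satisfying ($\boldsymbol f$) and ($\boldsymbol U$), with $n=2$, for which (\ref{Holder}) fails at $t=1$ whenever $\beta<\beta_*$, whatever $L$ and $\delta_o$ are.
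\end{proposition}

\section{The Cauchy Problem with Large Data}
\label{sec:Large}

Fix $\bar u\in\BV$ with range in a compact set $\mathcal K\subset\Omega$. Let $\mathcal U_\delta$ be the set of functions with total variation less than $\delta$ and values at distance less than $\delta$ from $\mathcal K$. By~\cite[Theorem~1]{BB}, there are $0<\delta_1<\delta_2$, depending only on $f$ and $\mathcal K$, with the following property. The vanishing viscosity semigroup is defined and $\Lu$ Lipschitz on $\mathcal U_{\delta_2}$, its trajectories are weak solutions whose jumps satisfy Liu's condition, and those starting in $\mathcal U_{\delta_1}$ stay in $\mathcal U_{\delta_2}$.

Call $x_i$ the finitely many points where $\bar u$ jumps by at least $\delta_1$. We consider the data
\[
\mathcal N_\rho=\left\{\bar u\circ\varphi+w\ :\ \begin{array}{l}\varphi\mbox{ is an increasing homeomorphism of }\R\\ \sup|\varphi-\mathrm{Id}|+\norm{w}_{\BV}\leq\rho\end{array}\right\}.
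\]

\begin{theorem}\label{thm:main}
Assume ($\boldsymbol f$) and let the Riemann problem at each $x_i$ have a solution $U^i$ satisfying ($\boldsymbol U$) and ($\boldsymbol S$). Fix $\beta\in\left]0,1\right[$ larger than the exponents $\beta_*$ of all the $U^i$. There exist positive $T,\rho,\delta_o,L$ and finitely many open intervals $J$, each containing at most one $x_i$, such that the $J_T$ cover $\R$ and:
\begin{enumerate}[i)]
\item for all $u_o=\bar u\circ\varphi+w\in\mathcal N_\rho$, problem~(\ref{CP}) has a solution $u$ on $[0,T]$;
\item for each $J$ and $t\in\left]0,T\right]$, extend $u(t)|_{J_t}$ by constants. If $x_i\in J$, this function belongs to the domain $\D_t^{\delta_o}$ of $U^i$, with the origin placed at $\varphi^{-1}(x_i)$. If $J$ contains no $x_i$, it belongs to $\mathcal U_{\delta_2}$ and, for a.e.~$t$, its jumps satisfy Liu's condition;
\item $u$ is the only solution to~(\ref{CP}) with property ii);
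\item the solutions with any two data in $\mathcal N_\rho$ satisfy~(\ref{Holder}) for $t\in[0,T]$.
\end{enumerate}
\end{theorem}

\noindent Apart from the states attained by the $U^i$, only strict hyperbolicity is required. Uniqueness is asserted among the solutions that stay close to the chosen $U^i$ in the sense of~ii). The hypotheses can be checked in two classical cases.

\begin{proposition}\label{prop:appl}
\begin{enumerate}[a)]
\item Consider $\partial_t\tau-\partial_xv=0$, $\partial_tv+\partial_xP(\tau)=0$, where $P'<0$ and the zeros of $P''$ are simple. Let $U$ be the Liu admissible solution to a Riemann problem, with $P''\neq0$ at its left, middle and right states. Then ($\boldsymbol U$) holds and $\beta_*=0$.
\item Consider the $3\times3$ Euler equations of a polytropic gas with adiabatic exponent $\gamma>2/(12\sqrt2-15)\approx1.015$. Every entropy admissible Riemann solution without vacuum satisfies ($\boldsymbol U$) and ($\boldsymbol S$).
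\end{enumerate}
\end{proposition}

\noindent In case~a), the composite waves have arbitrary size and~(\ref{Holder}) holds with every H\"older exponent less than $1$. In case~b), the $\BV$ condition was already analyzed in~\cite{Schochet,L04}, and we include a short computation for completeness. What is new there is the continuous dependence given by Theorem~\ref{thm:main}, since the $\Lu$ condition of~\cite{L04} covers all data only for $\gamma$ above approximately $1.056$.

\section{Proofs Related to Section~\ref{sec:RP}}
\label{sec:P1}

The letters $C$ and $c$ stand for positive constants that may depend on $f$, $U$, $\beta$ and the weights, but never on time or on the small parameters $\eta$ and $\delta$. We choose $\eta$ first, and then $\delta$. The Lax curves $\sigma\to\psi_j(\sigma)(u)$ and the integral curves $\sigma\to\mathcal R_j(\sigma)(u)$ of $r_j$ are as in~\cite[Chapter~5]{Book}, with $\sigma$ equal to the increment of $\lambda_j$ in the genuinely nonlinear case. Square brackets denote the right value minus the left one.

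\begin{proof}[Proof of Lemma~\ref{lem:S}]
Differentiate $Df\,r_j=\lambda_jr_j$ along $r_k$ and $Df\,r_k=\lambda_kr_k$ along $r_j$. The symmetry of $D^2f$ gives, for $i,j\neq k$,
\[
(\lambda_i-\lambda_k)B_{ij}=(\lambda_j-\lambda_k)\Gamma_{ij}-\delta_{ij}\,\nabla\lambda_j\cdot r_k.
\]
Put $\omega_j=|\lambda_j-\xi|\,w_j$, with $\xi$ frozen at the finite endpoint if $I_p$ is unbounded. Then~(\ref{S2}) becomes the second inequality in~(\ref{BVc}). On bounded intervals, $\varsigma_j\omega_j'+\chi\mathcal B_j$ equals the left hand side of~(\ref{S1}) minus $w_j$. Hence ($\boldsymbol S$) is equivalent to
\begin{equation}\label{BVs}
\varsigma_j\omega_j'+\chi\mathcal B_j\leq-2c_o\ \mbox{ on bounded }I_p,\qquad\sum_a|\tilde R_{ab}|\,\omega_a<\omega_b\ \mbox{ at all }s_p,
\end{equation}
for some $c_o>0$. To pass from~(\ref{BVc}) to~(\ref{BVs}), solve from left to right the linear equations $\varsigma_j\tilde\omega_j'+\chi\mathcal B_j(\tilde\omega)=-1$ on the bounded intervals, with $\tilde\omega_a=\tilde\omega_b-1$ at the cuts. Then add a small positive multiple of $\tilde\omega$ to $\omega$.
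\end{proof}

We extend each $w_j$ by constants outside $I_p$. Then~(\ref{S1}) and the first inequality in~(\ref{BVs}) hold in a neighborhood of $I_p$.

\begin{lemma}\label{lem:RP}
Let $(U^-,U^+,s)$ be a jump of $U$. For data close to $(U^-,U^+)$, the Riemann problem has a solution consisting of small waves $\sigma_a$ of the outgoing families, a jump with speed $\hat s$ satisfying~(\ref{Lax}) and, possibly, a small $k$-rarefaction attached to each genuinely nonlinear sonic side. Strengths and speed are Lipschitz functions of the data. No small wave appears if the data already form a Rankine--Hugoniot jump satisfying~(\ref{Lax}). Moreover, all Rankine--Hugoniot jumps close to a contact discontinuity of $U$ are contact discontinuities.
\end{lemma}

\begin{proof}
Let $v^-$ and $v^+$ be the states reached from the left and right data through the waves $\sigma_a$. On a genuinely nonlinear sonic side set, respectively,
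\[
\hat v^-=\mathcal R_k\big(\max\{\hat s-\lambda_k(v^-),0\}\big)(v^-),\qquad
\hat v^+=\mathcal R_k\big(\min\{\hat s-\lambda_k(v^+),0\}\big)(v^+).
\]
On any other side set $\hat v^\pm=v^\pm$. If $\sigma$ is the argument of $\mathcal R_k$, replacing $v$ with $\hat v$ changes $f(v)-\hat sv$ by $\int_0^\sigma(\sigma'-\sigma)\,r_k(\mathcal R_k(\sigma')(v))\,d\sigma'$. This is a $\mathbf{C^1}$ function of $(v,\hat s)$, with zero differential at the reference point. Therefore $[f(\hat v)]-\hat s[\hat v]$ is $\mathbf{C^1}$, and its derivatives in $\sigma_a$ and $\hat s$ at that point are $-(\lambda_a-s)r_a$ and $-[U]$. By~(\ref{Majda}), the Implicit Function Theorem gives a locally unique zero.

Inequality~(\ref{Lax}) holds by construction on genuinely nonlinear sonic sides, and by continuity on non sonic ones. Near a contact discontinuity, the Rankine--Hugoniot triples form an $(n+1)$-dimensional manifold, again by~(\ref{Majda}). The triples $(v,\mathcal R_k(\sigma)(v),\lambda_k(v))$ form a submanifold of the same dimension, so the two coincide locally.
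\end{proof}

We now construct approximate solutions. Fix $0<t_o<T$, a large integer $N\geq1/\delta$, and set $\Delta t=(T-t_o)/N$, $t_\nu=t_o+\nu\Delta t$, $\eps=N^{-2}$. Start at time $t_o$ from a piecewise constant function in $\D_{t_o}^\delta$. By sampling, any element of $\D_{t_o}^{\delta/2}$ is an $\mathbf{L^1_{loc}}$ limit of such functions.

At each $t_\nu$ we \emph{restart}: all Riemann problems are solved, the large ones by Lemma~\ref{lem:RP}, and rarefactions are split into small fronts. On $[t_\nu,t_{\nu+1}[$ each large front $\gamma_p$ keeps a constant speed. The small fronts evolve by the algorithm in~\cite[Chapter~7]{Book} and are \emph{absorbed}, i.e.~deleted, when they reach a large front.

If $u(t_\nu)\in\D_{t_\nu}^\eta$, then its variation is at most $C\eta$ on intervals of length $4\hat\lambda\Delta t$ free of large fronts. Hence the estimates in~\cite[Section~7.3]{Book} apply locally during the step, since deleting fronts only lowers the functionals used there. The parameters of the algorithm can thus be chosen, in each step, so that:
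\begin{itemize}
\item there are finitely many interactions, each between two approaching fronts;
\item rarefaction fronts have size at most $\eps$ and move within $\eps$ of the characteristic speed of their right state, while the other physical fronts move within $\eps$ of their Rankine--Hugoniot speed;
\item the sum of $|\sigma\sigma'|$ over the interactions treated by the simplified solver is at most $\eps$, so that nonphysical fronts have total strength at most $C\eps$.
\end{itemize}
For the last property, recall that the interactions involving high generations have a geometrically small sum, while the number of the others is bounded independently of the threshold. Perturbing speeds, we let the new fronts move strictly away from the large ones. Interactions, absorptions, crossings of the cuts $x=s_pt$ and restarts are called \emph{events}.

A rarefaction front of the resonant family, lying in the region $\left]\gamma_p,\gamma_{p+1}\right[$ of a fan interval, is \emph{principal}. All other small physical fronts are \emph{secondary}. Let $\E(t)$ be the sum over the large fronts of
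\[
\big|[f(u)]-\dot\gamma_p[u]\big|+\big(\dot\gamma_p-\lambda_k(u(\gamma_p-))\big)^++\big(\lambda_k(u(\gamma_p+))-\dot\gamma_p\big)^+.
\]

\begin{lemma}\label{lem:BV}
For small $\delta$ and large $N$, the approximate solution is defined on $[t_o,T]$ and:
\begin{enumerate}[(a)]
\item $u(t)\in\D_t^{C\sqrt\delta}$, $|\dot\gamma_p-s_p|+\tv(\dot\gamma_p)\leq C\delta$, and the secondary fronts have total strength at most $C\delta$;
\item the sum of $|\sigma\sigma'|$ over all interactions is at most $C\delta$, and so is the total strength created, canceled, absorbed or carried across cuts after $t_o$;
\item $\int_{t_o}^T\E\,dt\leq C\Delta t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a large front $\gamma$ and $\nu\geq1$, let $O_\nu=|\Delta\dot\gamma|+\sum_a|\sigma_a|$ measure the change of speed and the outgoing waves at $t_\nu$. Sums over $\nu$ are understood to run also over the large fronts. Summing up to the current time, set
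\[
\I=\delta+\sum_{\rm interactions}|\sigma\sigma'|+\sum_\nu O_\nu.
\]
We argue as long as
\begin{equation}\label{boot}
u(t)\in\D_t^\eta,\qquad|\dot\gamma_p-s_p|\leq\eta,\qquad\I\leq\eta.
\end{equation}
Simplified interactions, nonphysical fronts and the splitting of fronts at restarts contribute $O(\eps)$ per step to each estimate below. This amounts to $O(\delta)$ in total.

\smallskip\noindent\emph{1. Secondary fronts.} Their initial strength is at most $C\delta$. Indeed, in a fan interval, the secondary waves of a small jump are bounded by $C$ times the sum of $|[\pi]|$ and the negative part of $[\lambda_k]$. An interaction adds at most $C|\sigma\sigma'|$, while a cancellation removes at least $\min\{|\sigma|,|\sigma'|\}$. A restart adds at most $O_\nu$ for each large front. No principal front leaves its region through a cut. Hence the secondary strength present at any time, the secondary strength absorbed and the canceled strength are all at most $C\I$. The same balance for the $j$-fronts upstream of a cut bounds the strength crossing it by $C\I$.

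Consider Glimm's potential for the approaching pairs of secondary fronts not separated by a large front. Its initial value and the increments due to newly created strength add up to at most $C\eta\I$. Apart from these, it drops by $|\sigma\sigma'|$ when two secondary fronts meet. When a principal front meets a shock of its family, $|\sigma\sigma'|\leq C\eta\min\{|\sigma|,|\sigma'|\}$. Therefore
\begin{equation}\label{I1}
\sum|\sigma\sigma'|\leq\I'+C\eta\I+C\delta,
\end{equation}
where $\I'$ is the part of the sum due to transversal fronts crossing principal ones.

\smallskip\noindent\emph{2. Large fronts.} In the step ending at $t_\nu$, let $A_\nu$ be $\eps$ plus the secondary strength absorbed by $\gamma$, and $A_\nu'$ the transversal strength absorbed. Let $G_\nu$ be the principal strength absorbed during the step or emitted at $t_\nu$.

On a genuinely nonlinear sonic side, say the left one, consider $\lambda_k(u(\gamma-))-\dot\gamma$. This quantity is nonnegative after each restart and at most $C\delta$ after the first. Absorbing a principal front $\sigma$ lowers it by $\sigma$ but leaves it above $-2\eps$, since that front was faster than $\gamma$. Absorbing any other front changes it by $O(|\sigma|)$. So it stays above $-CA_\nu$ during the step, and the rarefaction emitted at $t_\nu$ is at most $C(A_\nu+O_\nu)$. Adding all the increments, we bound also the absorbed principal strength, and obtain $\sum G_\nu\leq C\I$.

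The Rankine--Hugoniot conditions hold at $\gamma$ after each restart. Summing the jumps of $f(u)-\dot\gamma u$ over the absorbed and the emitted fronts, we get
\[
\sum_a(\lambda_a-s)\sigma_ar_a+\Delta\dot\gamma\,[U]=\sum_{\rm absorbed}(\lambda_b-s)\,\sigma\,r_b+O(e_\nu),
\]
where $e_\nu=\eta(A_\nu+O_\nu+G_\nu)+\eps$. Only transversal fronts contribute to the sum on the right. By~(\ref{Majda}),
\begin{equation}\label{refl}
|\sigma_a|\leq\sum_{\rm absorbed}|\tilde R_{ab}|\,|\sigma|+Ce_\nu,\qquad O_\nu\leq C(A_\nu'+e_\nu),\qquad\sum e_\nu\leq C\eta\I+C\delta.
\end{equation}

\smallskip\noindent\emph{3. A weighted sum.} Take $\omega$ as in~(\ref{BVs}). To a transversal $j$-front at $x=\xi t$ give the weight
\[
\omega_j(\xi)-\varsigma_j\big(\mathcal B_j(\xi)+c_o\big)\big(\lambda_k(u(t,x-))-\lambda_k(U_p(\xi))\big).
\]
The second term is present only in fan intervals and is $O(\eta)$. Let $\mathcal W\geq0$ be the weighted strength of the transversal fronts. Between events, the weights are constant in the unbounded regions. Elsewhere their time derivative is
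\[
\frac{|\dot x-\xi|}{t}\big(\varsigma_j\omega_j'+\chi(\mathcal B_j+c_o)+O(\eta)\big)\leq0.
\]
Let a $j$-front $\sigma$ cross a principal front $\sigma'$. A second order expansion of the Lax curves gives the outgoing strengths $\delta_{ij}\sigma+(\varsigma_jB_{ij}+O(\eta))\sigma\sigma'$, for $i\neq k$. The value of $\lambda_k$ on the left of the $j$-front changes by $\varsigma_j\sigma'+O(\sigma\sigma')$. Hence $\Delta\mathcal W\leq-(c_o-C\eta)|\sigma\sigma'|$. At any other interaction $\Delta\mathcal W\leq C|\sigma\sigma'|$, and $\mathcal W$ decreases at the cuts. By~(\ref{BVs}) and~(\ref{refl}), the absorptions in a step and the subsequent emission change $\mathcal W$ by at most $-cA_\nu'+Ce_\nu$.

Since $\mathcal W\leq C\delta$ initially, we get $\I'+\sum A_\nu'\leq C\delta+C\eta\I$. Together with~(\ref{I1}) and~(\ref{refl}), this gives $\I\leq C\delta$ if $\eta$ is small. Claim~(b) follows. So does~(c), since during a step $\E$ is bounded by $C$ times the strength absorbed in that step.

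\smallskip\noindent\emph{4. Closeness to $U$.} By~(b), the speeds $\dot\gamma_p$ and the traces $u(t,\gamma_p\pm)$ stay within $C\delta$ of their reference values, and $\mathcal V_p(u(t))\leq C\delta$. It remains to compare $\theta=\lambda_k(u)$ with $\Theta(\xi)=\lambda_k(U_p(\xi))$ in a fan interval. Note that $\Theta(\xi)$ is the projection of $\xi$ on $[\theta^-,\theta^+]$. For $y\in[\theta^-+C\delta,\theta^+-C\delta]$, summing over the fronts $x_\alpha$ of the region,
\[
\int_{\gamma_p}^{yt}(\theta-y)^+dx=\sum_\alpha\big[(\theta-y)^+\big]_\alpha\,(yt-x_\alpha)^+.
\]
A principal front appears with a nonnegative coefficient, which vanishes unless $\dot x_\alpha\geq y-\eps$. So the integral has derivative at most $C\delta$, and is itself at most $C\delta t$.

Suppose $\theta(t,x)\geq\Theta(x/t)+3\varrho$, with $\varrho\geq C\delta$, and take $y=\Theta(x/t)+\varrho$. Then $yt-x\geq\varrho t$. Moreover $\theta\geq y+\varrho$ on $[x,yt]$, because the negative variation of $\theta$ is at most $C\delta$. Thus $\varrho^2\leq C\delta$. The lower bound is symmetric, and~(a) follows.

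For small $\delta$, these estimates improve~(\ref{boot}) by an arbitrarily large factor, while one event worsens them by at most a fixed factor. Hence~(\ref{boot}) never fails.
\end{proof}

Fix a small $\bar\delta$. A \emph{limit solution} is an $\mathbf{L^1_{loc}}$ limit, at every time, of approximate solutions with $\delta\leq\bar\delta$, $N\to\infty$ and $\Delta t\to0$. By Helly's theorem and a diagonal argument, every datum in $\D_{t_o}^{\bar\delta/2}$ has a limit solution on $[t_o,+\infty[$.

\begin{lemma}\label{lem:lim}
Limit solutions satisfy Definition~\ref{def:sol} on their time interval. On a trapezoid $x\in J_t$ whose base has small variation and contains no large front, they agree with a trajectory of the standard semigroup of~\cite[Chapter~8]{Book}.
\end{lemma}

\begin{proof}
The errors in the Rankine--Hugoniot conditions add up to at most $C\eps+\E$, so the limit is a weak solution. On the trapezoids, the usual error formula~\cite[Theorem~2.9]{Book} gives the convergence to the semigroup trajectory. By Lemma~\ref{lem:RP}, it only remains to check~(\ref{Lax}) on a genuinely nonlinear sonic side of a large front $\gamma$, say the left one.

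In an approximate solution, set $\phi=(\dot\gamma-\lambda_k(u))^+$ and, for small $y>0$,
\[
Z(t)=\sum_\alpha m_\alpha|\sigma_\alpha|\Big(1-\frac{\gamma-x_\alpha}{y}\Big),
\]
the sum being over the fronts in $\left]\gamma-y,\gamma\right[$. Here $m_\alpha=\phi(x_\alpha+)$ for principal fronts, $m_\alpha=-\varsigma_j$ for transversal $j$-fronts, and $m_\alpha=0$ otherwise. By Lemma~\ref{lem:BV}, both $|Z|$ and the sum of its upward jumps are bounded by $C$. Between events,
\[
y\,\dot Z\leq-\sum_{\rm principal}\sigma_\alpha\,\phi(x_\alpha+)^2-c\sum_{\rm transversal}|\sigma_\alpha|+C\eps.
\]
From left to right, $\phi$ does not decrease across $k$-shocks. Hence $\phi(\gamma-y)^3\leq C(\E+\eps-y\dot Z)$ and, on bounded time intervals, $\int\phi(t,\gamma(t)-y)^3dt\leq Cy+o(1)$. The speeds $\dot\gamma$ converge in $\Lu$, having bounded variation. So the limit satisfies this inequality for a.e.~$y$, without the $o(1)$. Letting $y\to0$ gives~(\ref{Lax}).
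\end{proof}

To compare two solutions we use the averaged matrix $\int_0^1Df(v+\vartheta(u-v))\,d\vartheta$, as in~\cite{HL,LeF}. For nearby states $u,v$, call $\mu_i(u,v)$ its eigenvalues and $\ell_i(u,v)$ its left eigenvectors, normalized by $\ell_i\cdot r_i(\frac{u+v}2)=1$. They are smooth and symmetric in $(u,v)$. Given a speed $\dot x$, define
\[
z_i=\ell_i\cdot(u-v),\qquad F=f(u)-f(v)-\dot x\,(u-v),\qquad F_i=\ell_i\cdot F=(\mu_i-\dot x)z_i.
\]

\begin{lemma}\label{lem:front}
Let $u^-$, $u^+=\psi_j(\sigma)(u^-)$ and $v$ be within $O(\eta)$ of one state of $U$, with $\sigma\leq\eps$ in the case of a rarefaction. Assume that $e=|\dot x-\mu_j(u^-,u^+)|+\eps$ is small. Compute $z_i^\pm$, $F_i^\pm$ at $(u^\pm,v)$ and write $|F|=\sum_i|F_i^-|$. Set $D=|F_j^-|$ if $z_j^-z_j^+\leq0$, and $D=0$ otherwise. Then
\begin{align}
[F_i]&=\frac\sigma2\sum_m\big((Dl_i\,r_j)\cdot r_m\big)F_m^-+O(|\sigma|)\,(\eta|F|+e),\label{f1}\\
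[\sgn(z_j)F_j]&\leq-D+C_o|\sigma|\,(|F|+e),\label{f2}\\
F_j^-&\leq-|F_j^-|+2D+C\eta\,(|F|+e),\label{f3}
\end{align}
where $C_o$ depends only on $f$ and $U$.
\end{lemma}

\begin{proof}
We have $[F]=O(|\sigma|e)$ and, by symmetry, $[\ell_i]=\frac\sigma2Dl_i\,r_j+O(\eta|\sigma|)$. This proves~(\ref{f1}). Hence $z_i^\pm=O(|F|+e)$ for $i\neq j$. Moreover $[z_j]=\sigma(1+O(\eta))$, so that $|z_j^\pm|\leq2|\sigma|$ when $z_j^-z_j^+\leq0$. In this case~(\ref{f3}) is trivial. In the opposite case, (\ref{f2}) follows from~(\ref{f1}).

Let the $j$-th field be linearly degenerate. For fixed $u$, the $z_i$ are coordinates for $v$. The $j$-th axis is the contact curve through $u$, and on it $\mu_j=\lambda_j(u)$. Thus
\begin{equation}\label{LD}
|\mu_j(u,v)-\lambda_j(u)|\leq C\sum_{i\neq j}|z_i|.
\end{equation}
So $|F_j^\pm|\leq C|z_j^\pm|(|F|+e)$, which gives the remaining claims.

Let the field be genuinely nonlinear. Expanding $\mu_j(u^\pm,\cdot)$ around $u^\mp$,
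\[
F_j^\pm=-\big(\tfrac12+O(\eta)\big)z_j^-z_j^++O(|z_j^\pm|)\,(|F|+e).
\]
If $z_j^-z_j^+>0$, this gives~(\ref{f3}). Assume $z_j^-z_j^+\leq0$. For a rarefaction, $|F_j^\pm|\leq C\sigma(|F|+e)$, because $\sigma\leq e$. For a shock, $z_j^-\geq0\geq z_j^+$, the left hand side of~(\ref{f2}) is $-F_j^--F_j^+$, and $F_j^\pm\geq-C|\sigma|(|F|+e)$. In both cases~(\ref{f2}) follows.
\end{proof}

\begin{proposition}\label{prop:L1}
Let $\bar\delta$ be small and $u,v$ be limit solutions, both defined on $[\tau,t]$, with $\tau>0$. If $J$ is bounded and $J_t\supset[-\hat\lambda t,\hat\lambda t]$, then
\[
\norm{u(t)-v(t)}_{\Lu(J_t)}\leq C\,(t/\tau)^\beta\,\norm{u(\tau)-v(\tau)}_{\Lu(J_\tau)}.
\]
\end{proposition}

\begin{proof}
It suffices to prove the estimate, up to $o(1)$, for two approximate solutions $u,v$. By Lemma~\ref{lem:BV}, they satisfy~(\ref{boot}) with $\eta$ as small as we wish. Below, $\eps$ and $\E$ denote the sums of the corresponding quantities for $u$ and $v$.

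\smallskip\noindent\emph{1. Weights for the resonant families.} Start from weights satisfying~(\ref{S1})--(\ref{S2}) with an exponent smaller than $\beta$. If $k$ is resonant in $I_p$, define there
\[
w_k(\xi)=\kappa\Big(1+\sum_s\big(|\xi-s|+\kappa^{4/\beta}\big)^{-\beta/2}\Big),
\]
the sum being over the endpoints of $I_p$ that are jumps. At these endpoints $w_k\geq1/\kappa$. On the other hand, $\int_{I_p}w_k$ and the values of $w_k$ at cuts are $O(\kappa)$. Since these jumps are sonic, $|\lambda_k-\xi|\leq|\xi-s|$, and so $(\lambda_k-\xi)w_k'\leq\frac\beta2w_k$.

In a fan interval, replace each transversal $w_j$ with $w_j-2C_o\varsigma_j\int_{s_p}^\xi\chi w_k$, a change of size $O(\kappa)$, and then set
\[
H_j=\varsigma_j\Gamma_{jj}w_j+\sum_{i\neq j,k}|\Gamma_{ij}|w_i+2C_ow_k+2\kappa.
\]
In all other cases set $H_j=0$. Fix $\kappa$ small and extend the weights by constants. Then~(\ref{S2}) holds with \emph{all} the characteristics included, and for \emph{all} families
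\begin{equation}\label{Sfull}
(\lambda_j-\xi)w_j'+\chi|\lambda_j-\xi|H_j\leq\beta w_j-c.
\end{equation}

\smallskip\noindent\emph{2. Aligning the large fronts.} Let $\gamma_p$ and $\gamma_p+h_p$ be the large fronts of $u$ and $v$, so that $|h_p|\leq2\eta t$ and $|\dot h_p|\leq2\eta$. Take smooth $\zeta_p(\xi)\in[0,1]$, equal to $1$ for $|\xi-s_p|\leq\sqrt\eta$ and to $0$ for $|\xi-s_p|\geq2\sqrt\eta$, with $|\zeta_p'|\leq2/\sqrt\eta$. Define
\[
\tilde v(t,x)=v\Big(t,\,x+\sum_ph_p(t)\,\zeta_p(x/t)\Big).
\]
This change of variable has $x$-derivative $1+O(\sqrt\eta)$. The large fronts of $\tilde v$ are those of $u$, and $|u-\tilde v|\leq C\eta$. Since $|u-v|\geq c$ between $\gamma_p$ and $\gamma_p+h_p$, while $\norm{v-\tilde v}_{\Lu}\leq C\sum|h_p|$,
\begin{equation}\label{equiv}
c\,\norm{u-v}_{\Lu(J_t)}\leq\norm{u-\tilde v}_{\Lu(J_t)}+\sum|h_p|\leq C\norm{u-v}_{\Lu(J_t)}.
\end{equation}
A front of $v$ with speed $\Lambda$ becomes a front of $\tilde v$ whose speed $\dot x$ satisfies
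\[
\Lambda-\dot x=\sum_p\Big(\dot h_p\zeta_p+\frac{h_p}t\,\zeta_p'\,(\dot x-\xi)\Big).
\]
In particular, $|\dot x-\xi|\leq2|\Lambda-\xi|+C\eta$ and $|\Lambda-\dot x|\leq C\sqrt\eta$.

The small fronts in the support of $\zeta_p$ have total strength at most $C\sqrt\eta$. They also satisfy $\sum|\sigma|\,|\dot x-\xi|\leq C\eta$. Indeed, $|\Lambda-\xi|\leq C\eta$ for the principal fronts located where $\chi=1$, and all the others have total strength at most $C\eta$. With $e$ as in Lemma~\ref{lem:front}, summing over the small physical fronts of $u$ and $\tilde v$, we obtain
\begin{equation}\label{speed}
\sum|\sigma|\,e\leq C\sqrt\eta\sum_p\big(|\dot h_p|+|h_p|/t\big)+C\eps.
\end{equation}

\smallskip\noindent\emph{3. The functional.} For $x\in\left]\gamma_p,\gamma_{p+1}\right[$, let $S_j^u$ and $S_j^v$ be the total strengths of the $j$-fronts of $u$ and of $\tilde v$ in $\left]\gamma_p,x\right[$. Let $\hat S_j$ be the part of $S_j^u+S_j^v$ due to secondary fronts, and $S$ the total strength of the principal fronts of both functions in $\left]\gamma_p,x\right[$. With $z_i,\mu_i$ computed at $(u,\tilde v)$, define
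\begin{align*}
W_i&=w_i(\xi)+K\sum_{j\neq i}\sgn(j-i)\,\hat S_j-\varsigma_iH_i(\xi)\Big(\frac S2+\theta^--\lambda_k(U_p(\xi))\Big),\\
Y_i&=K(S_i^u-S_i^v),\qquad\qquad\Phi(t)=\int_{J_t}\sum_i\big(W_i|z_i|+Y_iz_i\big)\,dx.
\end{align*}
The last term in $W_i$ is present only for transversal $i$ in fan intervals. The large constant $K$ is chosen before $\eta$, and the constants $C$ below do not depend on it. In a fan interval, both $S_k^u$ and $S_k^v$ equal $\lambda_k(U_p(\xi))-\theta^-+O(\eta)$. Hence $W_i=w_i+O(K\eta)$, $Y_i=O(K\eta)$, and $\Phi$ is equivalent to $\norm{u-\tilde v}_{\Lu(J_t)}$.

By Lemma~\ref{lem:BV}(b), the changes of $W_i$ and $Y_i$ at the events, measured in the sup norm, add up to at most $CK\bar\delta$. So all the events together multiply $\Phi$ by at most $2$. Between events, $\Phi$ is Lipschitz and the endpoints of $J_t$ give a nonpositive contribution to $\dot\Phi$. Hence, a.e.,
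\begin{equation}\label{dPhi}
\dot\Phi\leq\int_{J_t}\sum_i\frac{\mu_i-\xi}t\,\partial_\xi W_i\,|z_i|\,dx+\sum_{\rm lines}\sum_iE_i,\qquad E_i=\big[W_i\sgn(z_i)F_i+Y_iF_i\big].
\end{equation}
The lines are the fronts and the cuts, and $F$ is computed with the speed of the line. A front of $u$ and one of $\tilde v$ have equal speeds at a.e.~time at which they coincide, and are then treated as two consecutive jumps. Since $\partial_\xi W_i=w_i'+\chi\varsigma_iH_i+O(\eta)$, and this derivative vanishes in the unbounded regions, (\ref{Sfull}) bounds the integral by $\beta\Phi/t$.

\smallskip\noindent\emph{4. Small fronts.} Nonphysical fronts contribute $O(\eps)$. Exchanging $u$ and $\tilde v$ changes the signs of $z_i$, $F_i$ and $Y_i$, so it suffices to consider a $j$-front $\sigma$ of $u$. Across it $[W_j]=0$ and $[Y_j]=K|\sigma|$. Since $W_j\geq2K|\sigma|$, Lemma~\ref{lem:front} gives
\begin{equation}\label{Ej}
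E_j\leq-K|\sigma||F_j^-|+(C_ow_j+CK\eta)\,|\sigma|\,(|F|+e).
\end{equation}
For $i\neq j$, we have $E_i=\sgn(i-j)\big[W_i|F_i|\big]+Y_i[F_i]$.

If the front is secondary, then $[W_i]=K\sgn(j-i)|\sigma|$. By~(\ref{f1}) and~(\ref{Ej}),
\[
\sum_iE_i\leq-(K-C)|\sigma||F|+C|\sigma|e.
\]
If it is principal, then $j=k$, $\sgn(i-k)=\varsigma_i$ and $[W_i]=-\varsigma_iH_i\sigma/2$. By~(\ref{f1}),
\[
\varsigma_i\big[|F_i|\big]\leq\frac\sigma2\Big(\varsigma_i\Gamma_{ii}|F_i^-|+\sum_{m\neq i}|\Gamma_{im}||F_m^-|\Big)+C\sigma(\eta|F|+e).
\]
Multiply by $W_i$, sum over $i\neq k$, and use~(\ref{Ej}) and the definition of $H_i$:
\[
\sum_iE_i\leq\sigma\Big(-\kappa\sum_{i\neq k}|F_i^-|-(K-C)|F_k^-|+CK\eta|F|\Big)+C\sigma e.
\]
For $K$ large and then $\eta$ small, $\sum_iE_i\leq C|\sigma|e$ in both cases.

\smallskip\noindent\emph{5. Large fronts and cuts.} At a large front $\gamma_p$, let $F_a,F_b$ be the $2n$ components of $F$ on the two sides, and set $X=\sum|F_a|+\sum|F_b|+|\dot h_p|$. Subtracting the approximate Rankine--Hugoniot conditions for $u$ and $v$ gives $[F]=-\dot h_p[\tilde v]+O(\E)$. By~(\ref{Majda}),
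\begin{equation}\label{Fout}
|F_a|\leq\sum_b|R_{ab}||F_b|+C\eta X+C\E,\qquad X\leq C\sum_b|F_b|+C\E.
\end{equation}
The terms $Y_iF_i$ are $O(K\eta X)$. Apart from them, an outgoing characteristic contributes $W_a|F_a|$ to $\sum E_i$, and a non sonic incoming one contributes $-W_b|F_b|$. A sonic one, say on the left, contributes
\[
-W_k|F_k|+2W_k|z_k|\,(\dot\gamma_p-\mu_k)^+.
\]
We claim that $\mu_k\geq\min\{\lambda_k(u),\lambda_k(\tilde v)\}-C\sum_{i\neq k}|z_i|$. In the linearly degenerate case this follows from~(\ref{LD}). In the genuinely nonlinear case it follows from
\[
\mu_k=\frac{\lambda_k(u)+\lambda_k(\tilde v)}2+O(|u-\tilde v|^2),\qquad|u-\tilde v|\leq C|\lambda_k(u)-\lambda_k(\tilde v)|+C\sum_{i\neq k}|z_i|.
\]
Thanks to the alignment, $u$ and $\tilde v$ are both evaluated at their own large front, where~(\ref{Lax}) holds up to $\E$. Hence $(\dot\gamma_p-\mu_k)^+\leq C(X+\E)$, while $|z_k|\leq C\eta$. The right side is symmetric. By~(\ref{S2}) and~(\ref{Fout}),
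\[
\sum_iE_i\leq\sum_aw_a|F_a|-\sum_bw_b|F_b|+CK\eta X+C\E\leq-2c_1|\dot h_p|+C\E,
\]
with $c_1>0$ independent of $\eta$. At a cut $F$ is continuous, and~(\ref{S2}) gives $\sum_iE_i\leq0$.

\smallskip\noindent\emph{6. Conclusion.} Insert these bounds and~(\ref{speed}) in~(\ref{dPhi}). If $C\sqrt\eta\leq\beta c_1$, we find
\[
\frac d{dt}\Big(\Phi+c_1\sum|h_p|\Big)\leq\frac\beta t\Big(\Phi+c_1\sum|h_p|\Big)+C(\eps+\E).
\]
Gronwall's lemma, Lemma~\ref{lem:BV}(c) and~(\ref{equiv}) yield the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RP}]
Let $\delta_o$ be a small multiple of $\bar\delta$. The function $U(x/t_o)+u_o(x)-U_o(x)$ belongs to $\D_{t_o}^{C\delta}$ and tends to $u_o$ in $\Lu$ as $t_o\to0$. A diagonal sequence of the corresponding approximate solutions proves~1), by Lemmas~\ref{lem:BV} and~\ref{lem:lim}.

We prove~2) and~3) in the local form~4), for bounded $J$. The general case follows by enlarging $J$. Let $u$ be a solution as in~4), with $u(\tau)$ extended by constants outside $J_\tau$. Let $u^\tau$ be a limit solution with datum $u(\tau)$ at time $\tau$. We claim that, for a.e.~$\tau$,
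\begin{equation}\label{tangent}
\norm{u(\tau+h)-u^\tau(\tau+h)}_{\Lu(J_{\tau+h})}=o(h)\qquad\mbox{as }h\to0+.
\end{equation}
We follow Bressan and De Lellis~\cite{BDL}. For a.e.~$\tau$, the following two estimates hold at all points $y$ and on all intervals $\left]y,y'\right[$ of small variation in $J_\tau$:
\begin{align}
\lim_{h\to0+}\frac1h\int_{y-\hat\lambda h}^{y+\hat\lambda h}|u-U^\sharp|(\tau+h,x)\,dx&=0,\label{sharp}\\
\limsup_{h\to0+}\frac1h\int_{y+\hat\lambda h}^{y'-\hat\lambda h}|u-U^\flat|(\tau+h,x)\,dx&\leq C\,\tv\big(u(\tau);\left]y,y'\right[\big)^2.\label{flat}
\end{align}
Here $U^\sharp$ is the jump $u(\tau,y\pm)$, possibly trivial, moving at its Rankine--Hugoniot speed. The function $U^\flat$ solves $\partial_tw+A\,\partial_xw=0$, $w(\tau)=u(\tau)$, with $A=Df(u(\tau,\frac{y+y'}2))$.

These estimates come from Steps 1--7 in~\cite{BDL}, which do not use the smallness of the whole solution. Indeed, (\ref{sharp}) follows from the structure of $\BV$ functions of two variables. For~(\ref{flat}), take $\tau$ a Lebesgue point of $t\to\tv(u(t);J_t)$. Use lower semicontinuity outside $[y,y']$ and~(\ref{sharp}) at $y,y'$. It follows that the variation of $u(t)$ on the shrinking interval exceeds that of $u(\tau)$ on $\left]y,y'\right[$ by a bounded quantity whose mean over $[\tau,\tau+h]$ tends to $0$. Then apply Duhamel's formula to $\partial_tu+A\partial_xu=\partial_x(Au-f(u))$.

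Away from the large fronts, $u^\tau$ satisfies~(\ref{sharp})--(\ref{flat}) with the same $U^\sharp$ and $U^\flat$, by~(\ref{Lax}), Lemma~\ref{lem:lim} and~\cite[Theorem~9.2]{Book}. At a large front $y$, replace $u(\tau)$ by its one sided limits at $y$ for $|x-y|<2\hat\lambda h$. The new datum lies in $\D_\tau^{2\delta_o}$, at $\Lu$ distance $o(h)$ from $u(\tau)$. By Lemma~\ref{lem:RP}, it has a limit solution equal to $U^\sharp$ for $|x-y|<\hat\lambda h$ at time $\tau+h$. By Proposition~\ref{prop:L1}, $u^\tau$ satisfies~(\ref{sharp}) also at $y$. Splitting $J_\tau$ into finitely many open intervals of arbitrarily small variation, we obtain~(\ref{tangent}).

Fix $t$. By Proposition~\ref{prop:L1}, $\norm{u^{\tau+h}(t)-u^\tau(t)}_{\Lu(J_t)}$ is at most $C(t/\tau)^\beta$ times the left hand side of~(\ref{tangent}), which is always $O(h)$. So $\tau\to u^\tau(t)|_{J_t}$ is locally Lipschitz on $\left]0,t\right]$, with zero derivative a.e. Hence $u(t)=u^\tau(t)$ on $J_t$, and~2) follows from Proposition~\ref{prop:L1}.

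Finally, solutions are Lipschitz in time, so that $\norm{u(\tau)-v(\tau)}_{\Lu(J_\tau)}\leq d+C\tau$. This gives~(\ref{Holder}) for $t\leq d$. If $0<d<t$, apply~2) with $\tau=d$. If $d=0$, let $\tau\to0$ in~2) and use $\beta<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix $q\in\left]1,3\right[$, $U_l=(1,q)$ and $U_r=(q,1)$. Let $\Omega$ consist of three small discs around $U_l$, $0$ and $U_r$, on which $f(u)$ equals, respectively,
\[
-U_l+\mathrm{diag}(2,3)(u-U_l),\qquad\mathrm{diag}(-2,2)\,u,\qquad U_r-\mathrm{diag}(3,2)(u-U_r).
\]
Let $U$ jump from $U_l$ to $0$ with speed $-1$, and from $0$ to $U_r$ with speed $1$. Then ($\boldsymbol U$) holds and no cut is needed. Each inner characteristic is reflected with coefficient $-q$. The weights $w_1=(2+\xi)^{-\beta}$ and $w_2=(2-\xi)^{-\beta}$ on $[-1,1]$, with large constants outside, satisfy~(\ref{S1})--(\ref{S2}) if $3^\beta>q$. Thus $\beta_*\leq\log_3q$.

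Set $g(y)=-qy/(3-4y)$. A small state $(u_1,u_2)$ forms a Rankine--Hugoniot jump with $U_l$ if and only if $u_2=g(u_1)$, and with $U_r$ if and only if $u_1=g(u_2)$. Add to $U_o$ the constant $(\delta,0)$ on $[-1,0[$. The Riemann problem at the origin now has a small middle state. It is nonzero, since $U_l+(\delta,0)$ and $0$ violate the Rankine--Hugoniot conditions. Hence its first component $y_0$ is nonzero.

The contact discontinuity issuing from $x=-1$ reaches the left shock at a time $t_0$. From then on, a single contact discontinuity bounces between the two shocks, hitting them at times $t_1<t_2<\cdots$. For $t\in\left]t_m,t_{m+1}\right[$, both states between the shocks have a component equal to $y_m$, where $y_{m+1}=g(y_m)$. So $|y_m|=(q/3)^{m+o(m)}$, the shock speeds tend to $\mp1$, and $t_{m+1}/t_m\to3$. This solution stays in $\D_t^{C\delta}$ and
\[
\norm{u(t)-U(\cdot/t)}_{\Lu}\geq t^{\log_3q+o(1)}\qquad\mbox{as }t\to+\infty.
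\]
Theorem~\ref{thm:RP} then forces $\beta_*=\log_3q$. The solution $u(t/r,x/r)$ is at distance $\delta r$ from $U(x/t)$ at $t=0$, and at least $r^{1-\beta_*+o(1)}$ at $t=1$. Let $r\to0$.
\end{proof}

\section{Proofs Related to Section~\ref{sec:Large}}
\label{sec:P2}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$ and $\delta_o<\delta_2$ as in Theorem~\ref{thm:RP}, valid for all the $U^i$, and $\delta\leq\delta_o$ with $L\sqrt\delta\leq\delta_o$. Around the $x_i$ choose disjoint bounded intervals such that, on a neighborhood of the closure of each, the variation of $\bar u$ off $x_i$ is less than $\delta/4$. Cover the rest of $\R$ with finitely many intervals such that, on a neighborhood of the closure of each, this variation is less than $\delta_1$. Choose $T$ so that the $J_T$ still cover $\R$ and each $x_i$ is farther than $3\hat\lambda T$ from the endpoints of its interval.

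For small $\rho$, restrict $u_o\in\mathcal N_\rho$ to each $J$ and extend it by constants. If $x_i\in J$, Theorem~\ref{thm:RP} gives a solution for $x\in J_t$, unique among those satisfying~ii). Otherwise, the semigroup of~\cite{BB} gives one.

The latter is also unique among those satisfying~ii), on any subinterval of $J$, by the local form of~\cite[Theorem~1.1]{BDL}. Indeed, this semigroup is Lipschitz and has finite propagation speed. It leaves Liu admissible jumps unchanged, and its trajectories satisfy~(\ref{sharp})--(\ref{flat}), see~\cite[Sections~12--15]{BB}. So the argument based on~(\ref{tangent}) applies.

On the overlap of two trapezoids there is no large wave. There, both local solutions lie in $\mathcal U_{\delta_2}$ and satisfy Liu's condition, which for small jumps near a regular state is equivalent to~(\ref{Lax}). Hence they agree. Gluing them proves~i), ii) and~iii).

Consider two data in $\mathcal N_\rho$, at $\Lu$ distance $d$. On the intervals containing no $x_i$, the semigroup is Lipschitz. Near $x_i$, the large jumps of the two data are at most $Cd$ apart. Translate one solution to make them coincide. This changes both the solution, in $\Lu$, and its interval of definition by $O(d)$. Then Theorem~\ref{thm:RP} applies on the common interval, and summing over the cover gives~iv).
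\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:appl}]
Rescaling the eigenvectors at a constant state only rescales the weights. In a rarefaction of the first or of the last family, all transversal characteristics move in the same direction. There, (\ref{S1}) or~(\ref{BVc}) can be solved with equality, backward from arbitrary positive values at the exit. The solution is positive, since the off diagonal terms have a favorable sign. Hence the weights can be chosen one after the other, going upstream, and only closed loops of reflections impose a restriction. In both systems, such loops lie between the $1$-waves and the $n$-waves.

\smallskip\noindent a) Each of the two waves is obtained from a convex or concave envelope of $P$, so it has finitely many pieces and its jumps satisfy~(\ref{Lax0}). At a simple zero of $P''$ the graph crosses its tangent, so such a point is not an interior contact point of an envelope. Thus all states of $U$ are regular.

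With $\mathsf c=\sqrt{-P'}$, we may take $r_1=(1,\mathsf c)$ and $r_2=(1,-\mathsf c)$. A jump with speed $s$ is parallel to $(1,-s)$, which gives~(\ref{Majda}). A loop exists only if the middle state is bounded by two jumps that are not sonic on its side. At each of them $|R|=(\mathsf c-|s|)/(\mathsf c+|s|)<1$. So nearly equal constant weights on the middle state satisfy~(\ref{S1})--(\ref{S2}) for every $\beta>0$.

\smallskip\noindent b) All states are regular. Entropy waves end in the interval where they are resonant, so their weights between the outer waves can be taken arbitrarily small. Measure an acoustic wave by its pressure jump divided by $\sqrt Z$, where $Z$ is the acoustic impedance.

At the contact discontinuity, (\ref{Majda}) amounts to $Z^-+Z^+\neq0$. The reflection and transmission coefficients are $\pm q$ and $\sqrt{1-q^2}$, with $q=(Z^+-Z^-)/(Z^++Z^-)$. Their moduli add up to at most $\sqrt2$.

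At a shock, let $m\in\left]0,1\right[$ be the inverse square of the upstream Mach number, and $\mathsf M<1$ the downstream Mach number. Then~(\ref{Majda}) amounts to $1+m+2\mathsf M\neq0$. The acoustic reflection coefficient is $(y-1)/(y+1)$, with $y=2\mathsf M/(1+m)$, see~\cite[\S\S~89--91]{LL}. We have $y<2$ and
\[
y^2=\frac{4(\gamma-1+2m)}{(2\gamma-(\gamma-1)m)(1+m)^2}\geq\frac{2(\gamma-1+2m)}{\gamma(1+3m)}\geq\min\Big\{\frac{2(\gamma-1)}\gamma,\frac12\Big\}>(3-2\sqrt2)^2,
\]
the last inequality being the assumption on $\gamma$. So this coefficient has modulus less than $1/\sqrt2$. Give weight $1$ to the acoustic waves moving away from the contact discontinuity, and a weight slightly larger than $\sqrt2$ to those moving toward it. Then~(\ref{BVc}) holds, and Lemma~\ref{lem:S} gives ($\boldsymbol S$).
\end{proof}

\end{document}
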